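\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\tpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1. ---} }
\newcommand{\epoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\em #1.} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\noindent\refstepcounter{subsection}{\bf\thesubsection.} {\bf #1.} }
\newcommand{\bpf}{\par\noindent{\em Proof. }}
\newcommand{\epf}{\qed\vspace{6pt}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
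\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\pagestyle{plain}
\title{Murphy's Law for curves on a fixed threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth projective threefold $X$. Which singularities appear on the
Hilbert scheme of smooth curves in $X$? We show that in characteristic $0$,
if $-K_X$ has no nonzero section, then all singularities of finite type over
$\Z$ appear, up to smooth factors and with their exact scheme structure. The
same holds for stable sheaves and for vector bundles on $X$, and in positive
characteristic when the Picard scheme is smooth.

It follows that a non-uniruled complex threefold satisfies Murphy's Law if and
only if its canonical bundle is nontrivial. The law also holds for the blow-up
of $\proj^3$ along any smooth curve lying on no quartic, and, over $\Z$, for
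one explicit rational threefold.

The proof uses Serre duality to turn the endomorphisms of a vector bundle into
equations for the deformation space of another sheaf. The unwanted
deformations that could disturb these equations are ruled out by the absence
of anticanonical sections.
\end{abstract}
\maketitle
\tableofcontents

{\parskip=8pt

\section{Introduction}

Following Vakil \cite{V}, two pointed schemes have the same {\em singularity
type} if they are joined by a chain of smooth morphisms of pointed schemes,
and a moduli space satisfies {\em Murphy's Law} if it exhibits the type of
every point of every scheme $Z$ of finite type over $\Z$. For a moduli space
over an algebraically closed field $k$, we use $k$-morphisms and ask for the
types of all closed points of all the schemes $Z_k$. When $k$ is algebraic
over its prime field, these are all the singularities of finite type over $k$.

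Vakil proved the law for smooth curves in projective space, allowing the
ambient dimension to grow with the singularity. Here the ambient variety is
fixed in advance, and has dimension three.

\tpoint{Main Theorem}\label{main}
{\em Let $X$ be a smooth connected projective threefold over an algebraically
closed field. Assume that its Picard scheme is smooth (this is automatic in
characteristic $0$), and that
$$H^0(X,K_X^{-1})=0.$$
Then Murphy's Law holds for each of the following.
\begin{enumerate}
\item[{\bf M1.}] the Hilbert scheme of smooth connected curves in $X$
\item[{\bf M2.}] the moduli space of stable sheaves on $X$ (torsion-free
sheaves of rank $1$ suffice)
\item[{\bf M3.}] the versal deformation spaces of vector bundles on $X$
\end{enumerate}}

The hypothesis on $K_X$ cannot be omitted. Away from the uniruled case it is
also necessary, so we get a classification.

\tpoint{Corollary}\label{dichotomy}
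{\em Let $X$ be a smooth connected projective threefold in characteristic $0$
that is not uniruled. Then each of the spaces {\bf M1--M3} satisfies Murphy's
Law if and only if $K_X\not\cong\oh_X$.}

Many uniruled threefolds are covered as well. The next two statements come
from rational ones.

\tpoint{Corollary}\label{secant}
{\em Fix a smooth curve $\Gamma\subset\proj^3_k$ lying on no quartic surface.
Let $H_{\Gamma,n}$ be the scheme parametrizing families of smooth connected
curves in $\proj^3$ whose intersection with $\Gamma$ is finite and flat of
degree $n$. Then $\coprod_n H_{\Gamma,n}$ satisfies Murphy's Law.}

\tpoint{Theorem}\label{arithmetic}
{\em Let $\cX$ be smooth and projective over $\Z$. Suppose its geometric fibers
are connected threefolds with $H^1(\oh)=H^0(K^{-1})=0$. Then the Hilbert scheme
of smooth connected curves in $\cX$ satisfies Murphy's Law over $\Z$. One such
$\cX$ is $S\times\proj^1$, where $S$ is obtained from $\proj^2_\Z$ by thirteen
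blow-ups along sections.}

Vakil asked whether the law holds for curves in $\proj^3$ \cite[Section~2]{V}.
We do not settle that case, since $\proj^3$ has anticanonical sections. In
characteristic $0$, the results here answer the same question for every
threefold other than those with a nonzero effective anticanonical divisor.

\bpoint{Philosophy}
The principle behind \cite{V}, which goes back to Mumford, is that a moduli
space should be arbitrarily singular unless some structure prevents it. For
curves on a threefold one such structure is well known. A trivialization of
$K_X$ makes obstructions dual to deformations, and this restricts the
singularities. Theorem~\ref{main} says that there is no restriction of any
kind unless $K_X^{-1}$ has a section. In particular, the answer is not
determined by the numerical class of $K_X$. Here are some examples over $\C$.

\begin{center}
\begin{tabular}{|l|l|}\hline
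{\em The law fails for curves on} & {\em The law holds for curves on}\\ \hline
a smooth quintic in $\proj^4$ & a smooth hypersurface of degree $\geq 6$ in $\proj^4$\\
(K3 surface) $\times$ (elliptic curve) & (Enriques surface) $\times$ (elliptic curve)\\
an abelian threefold & an abelian threefold blown up at a point\\ \hline
\end{tabular}
\end{center}

The proof shows where the anticanonical sections enter. On any threefold it is
easy to find all singularities on {\em strata} of deformation spaces, namely
the loci where a sheaf keeps all of its endomorphisms (Section~\ref{start}).
The difficulty is to make such a stratum into an entire deformation space. To
do so we replace the sheaf by a vector bundle $E$, and attach many sheaves
$L_i$, supported on disjoint curves, to a sum of copies of $E\otimes K_X$. This
introduces equations, with values in the spaces
$$\Ext^3(L_i,E\otimes K_X)=\Hom(E,L_i)^*,$$
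and enough of them will cut out the stratum. It also introduces unwanted
variables, which come from the spaces $\Hom(E\otimes K_X,L_i)$. If $K_X^{-1}$
has no section, we can arrange that the first group of spaces is nonzero while
the second vanishes (Sections~\ref{tight} and~\ref{core}). A degeneracy locus
then takes us from sheaves to smooth curves (Section~\ref{curves}).

\epoint{Notation}\label{notation}
We prove Theorems~\ref{main} and~\ref{arithmetic} together. Let $k$ be
algebraically closed, and let $\Lambda$ be either $k$ or, in positive
characteristic, the ring of Witt vectors $W(k)$. Let $\cX$ be smooth and
projective over $\Lambda$, with closed fiber a connected threefold $X$. Fix a
very ample $\oh(1)$ on $\cX$, and write $K$ for the relative canonical bundle.
We assume throughout that $\Pic_{\cX/\Lambda}$ is smooth over $\Lambda$ at the
identity. Thus a line bundle on $X$ that extends to $\cX$ has a power series
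ring over $\Lambda$ as its deformation ring.

The letter $A$ denotes a local Artin $\Lambda$-algebra with residue field $k$,
and $A'\to A$ a surjection of such algebras with kernel of length $1$. A
deformation $F_A$ of a coherent sheaf $F$ on $X$ is an $A$-flat coherent sheaf
on $\cX_A$ whose restriction to $X$ is identified with $F$. A {\em lift} $F'$
of $F_A$ is a deformation over $A'$ whose restriction is identified with $F_A$.

A family over a complete Noetherian local $\Lambda$-algebra $R$ is a compatible
system of deformations over its Artin quotients. It is {\em versal} if, given
$R\to A$, every lift of the induced deformation is induced by some $R\to A'$
lifting $R\to A$. In that case $R$ is a power series ring over the miniversal
deformation ring. We write $R[[\mathbf t]]$ for a power series ring over $R$ in
an unspecified finite number of variables.

\section{Earlier work, and open questions}\label{history}

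\bpoint{Hilbert schemes}
Mumford found a generically nonreduced component of the Hilbert scheme of
smooth space curves \cite{Mu}. Mukai and Nasu found such components for many
uniruled threefolds \cite{MN}. The informal statement of Murphy's Law is in
\cite[p.~18]{HM}. Vakil's theorem \cite{V} covers smooth curves in projective
spaces of unbounded dimension, surfaces in $\proj^4$, and stable sheaves on
$\proj^5$. For points, Erman proved the law for Hilbert function strata
\cite{Er}, and Jelisiejew proved it up to retraction for the Hilbert scheme of
$\mathbb A^{16}$ \cite{Je}. Jelisiejew also has to pass from a stratum to a
whole deformation space. He does so by a different method, based on the
Bia\l ynicki-Birula decomposition.

\bpoint{Sheaves on threefolds}
Moduli spaces of sheaves on a complex Calabi--Yau threefold are locally
critical loci \cite{Th,JS,BBJ}. The negative half of Corollary~\ref{dichotomy}
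is an elementary instance of this known phenomenon, and we include its short
proof in Section~\ref{curves}. In topology, Kapovich and Millson proved a
universality theorem for representation schemes of fundamental groups of
closed $3$-manifolds \cite{KM}. There the manifold depends on the singularity.

Two of our auxiliary tools have a long history. Deformations of a bundle and
of its syzygy bundle are compared by Fantechi and Mir\'o-Roig \cite{FM}, and
Lemma~\ref{syzygy} and Proposition~\ref{tighten} use variants of that
comparison. The passage from bundles to smooth subvarieties of codimension $2$
is the classical construction by degeneracy loci \cite{Kl}. The main new step
is Theorem~\ref{stratum}.

\bpoint{Open questions}
Which singularities occur for complex threefolds with a nonzero effective
anticanonical divisor, and above all for $\proj^3$? Can the bundles in {\bf M3}
be taken stable of rank $2$? Can the hypothesis on the Picard scheme be removed
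in positive characteristic?

\section{Preliminaries on deforming sheaves}\label{prelim}

\epoint{Standard facts}\label{facts}
We use the following; see for example \cite[Chapter~2]{HL}.

(i) {\em Flatness.} If a map of deformations is injective on $X$, it is
injective with flat cokernel. If it is surjective on $X$, it is surjective with
flat kernel. A bounded complex of deformations that restricts to a resolution
on $X$ is a resolution of a flat sheaf.

(ii) {\em Obstructions.} The obstruction to lifting $F_A$ lies in $\Ext^2(F,F)$
and is compatible with direct sums. The lifts, if there are any, form a torsor
under $\Ext^1(F,F)$. Given lifts $F'$, $G'$ and a class
$u_A\in\Ext^i(F_A,G_A)$ restricting to $u$, the obstruction to lifting $u_A$ is
its image $o(u_A)\in\Ext^{i+1}(F,G)$ under the connecting homomorphism. For
homomorphisms,
$$o(v_Au_A)=v\,o(u_A)+o(v_A)\,u.$$
Changing $F'$ by $a$ and $G'$ by $b$ changes $o(u_A)$ by $\pm bu\pm ua$.
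Finally, given $F'$ and a flat quotient $F_A\to F_A/S_A$, the obstruction to
lifting it to a flat quotient of $F'$ lies in $\Ext^1(S,F/S)$.

(iii) {\em Base change.} If $\Ext^i(F,G)=0$ then $\Ext^i(F_A,G_A)=0$. If $F$ is
locally free, $\RHom(F_A,G_A)$ is represented, compatibly with base change, by
a complex of finite free $A$-modules $D^0\to D^1\to\cdots$ whose differentials
vanish modulo the maximal ideal. The map $\Hom(F_A,G_A)\to\Hom(F,G)$ is onto if
and only if $D^0\to D^1$ is zero. In that case $\Hom(F_A,G_A)$ is free and
commutes with base change.

\epoint{Spaced bundles}\label{spaced}
If $H^1(X,\oh)\neq0$, the bundle $\oh(-t)^{\oplus n}$ may be obstructed, so we
need a substitute for it. Call $P=\bigoplus_i\oh(-t_i)$ {\em spaced} if
$H^1(X,\oh(t_i-t_j))=0$ whenever $i\neq j$. This holds when the $t_i$ are far
apart. Then $\Ext^1(P,P)$ is the sum of the groups $\Ext^1$ of the summands. By
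induction on the length of $A$, every deformation of $P$ is a sum of
deformations of the summands. So deformations of $P$ always lift, and $P$ has a
versal family over $\Lambda[[\mathbf t]]$.

We say that $P$ is {\em sufficiently negative} if all the $t_i$ are
sufficiently large. For a given coherent sheaf $F$, Serre vanishing and duality
then give
\begin{equation}\label{serre}
\Ext^i(P,F)=0\quad(i\geq1),\qquad \Ext^i(F,P)=0\quad(i\leq2).
\end{equation}
Every $F$ is a quotient of a sufficiently negative spaced bundle. Indeed, it is
a quotient of a sum of copies of some $\oh(-t)$, and $\oh(-t)$ is a quotient of
$\bigoplus_{i=1}^4\oh(-t_i)$ for any $t_i>t$.

Suppose we have a family of deformations of $F$ over $R$, and a map $u:P\to F$
from a sufficiently negative spaced bundle. Add variables to $R$ for a versal
family of $P$. Over the new ring, the module of maps from $P$ to $F$ is free
and commutes with base change. Add further variables to parametrize its
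elements that restrict to $u$. We call this {\em adjoining the deformations of
$u$}. It replaces $R$ by $R[[\mathbf t]]$, and it has the following property.
Given $R[[\mathbf t]]\to A$, and a lift $R\to A'$ of its restriction inducing
$F'$, every lift $P'\to F'$ of $u_A$ is obtained by suitably lifting the new
variables.

\tpoint{Lemma}\label{syzygy}
{\em Let $0\to N\to P\to F\to0$ be exact, with $P$ spaced and sufficiently
negative. Let $P_A\to F_A$ be a deformation of the surjection, with kernel
$N_A$. Then every lift of $N_A$ is the kernel of a lift of $P_A\to F_A$.
Consequently, if $F$ has a versal family over $R$, then $N$ has one over
$R[[\mathbf t]]$.}

\bpf
Since $\Ext^2(F,P)=0$, the map $\Ext^1(P,P)\to\Ext^1(N,P)$ is onto. So, given
$N'$, we can choose the lift $P'$ so that $N_A\to P_A$ lifts, by
\ref{facts}(ii). The cokernel is a lift of $F_A$. For the last assertion,
adjoin the deformations of $P\to F$ and take the kernel.
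\epf

\section{The starting point: incidence schemes and endomorphisms}\label{start}

An {\em incidence scheme} is a locally closed subscheme of
$(\proj^2_\Z)^m\times(\proj^{2\vee}_\Z)^n$ parametrizing $m$ distinct points and
$n$ distinct lines, with a prescription of exactly which points lie on which
lines. The first four points are fixed at the standard projective frame. Each
line is required to contain at least three of the points, and any two of the
lines to meet in one of the points. We use the following form of Mn\"ev's
theorem \cite{Mn}, which builds on \cite{La} and is proved in
\cite[Theorem~1.3]{LV}.

\tpoint{Theorem (Mn\"ev, Sturmfels, Lafforgue, Lee--Vakil)}\label{mnev}
{\em The disjoint union of the incidence schemes satisfies Murphy's Law over
$\Z$.}

\epoint{Persistent deformations}\label{persistent}
Call a deformation $E_A$ of a coherent sheaf $E$ {\em persistent} if
$\End(E_A)\to\End(E)$ is onto. Call a family over $R$ {\em End-versal} if it is
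persistent over each Artin quotient, and has the lifting property of
\ref{notation} for all persistent lifts.

If $E'$ is a persistent lift of $E_A$, then $\End(E')\to\End(E_A)$ is onto.
Indeed, by flatness and induction on length,
$\End(E')\otimes M\to\Hom(E',E'\otimes M)$ is onto for every finite
$A'$-module $M$, and we may take $M=A$. The kernel of $\End(E')\to\End(E_A)$ is
nilpotent, so orthogonal idempotents lift. Hence any direct sum decomposition
of $E_A$ lifts to $E'$, and so does every map between its summands.

\tpoint{Proposition}\label{incidence}
{\em Let $R_0$ be the completed local ring, at a $k$-point, of the base change
to $\Lambda$ of an incidence scheme. Then some coherent sheaf $E$ on $X$ with
trivial determinant has an End-versal family over $R_0[[\mathbf t]]$.}

\bpf
Let $Y$ be defined over $\Lambda$ by the same conditions as the incidence
scheme, except that the first four points may form any projective frame. It is
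the product of the incidence scheme with $\mathrm{PGL}_3$. Put $V=k^3$.
Represent the given points by linear forms $\lambda_1,\dots,\lambda_m\in V^*$
and the given lines by vectors $v_1,\dots,v_n\in V$, so that incidence means
$\lambda_i(v_j)=0$.

Choose distinct points $x_1,\dots,x_m\in X$. Let $I_j$ be the ideal sheaf of
$\{x_i:\lambda_i(v_j)\neq0\}$, and put
$$F=\ker\Big(V\otimes\oh\xrightarrow{(\lambda_i)}\bigoplus_i\oh_{x_i}\Big),
\qquad E=\oh\oplus F\oplus\bigoplus_j I_j.$$
Each summand agrees with a trivial bundle outside a finite set, so maps between
summands are given by constant matrices. We have
$$\Hom(F,\oh)=V^*,\qquad \Hom(I_j,\oh)=k,\qquad \Hom(I_j,F)=kv_j.$$
Each summand has only scalar endomorphisms; for $F$, this is because a linear
map fixing a projective frame is a scalar. There are no other maps between
summands. Indeed, $F$ and the $I_j$ have no sections. A map $F\to I_j$ is a
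linear form proportional to $\lambda_i$ for every point off the $j$th line, and
there are at least two such points. A nonzero map $I_j\to I_l$ forces the marked
points of the $j$th line to lie on the $l$th, so $j=l$.

Let $R$ be the completed local ring of $\Pic_{\cX/\Lambda}\times\cX^m\times Y$
at the point given by $\oh$, the $x_i$ and the configuration. It has the form
$R_0[[\mathbf t]]$. Carry out the construction of $E$ over $R$, and tensor the
result with the universal deformation $\alpha$ of $\oh$. All the maps listed
above extend, so this family is persistent.

Now take $R\to A$ and a persistent lift $E'$ of $E_A$. By \ref{persistent},
$$E'=\alpha'\otimes\Big(\oh\oplus F'\oplus\bigoplus_j I_j'\Big)$$
for a line bundle $\alpha'$ lifting $\alpha_A$, and the inclusions over $A$ lift
to maps $F'\to\oh^{\oplus3}$ and $I_j'\to\oh$. These are injective with flat
cokernels. Hence $F'$ is defined by $A'$-points $x_i'$ of $\cX$ and linear forms
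$\lambda_i'$, and $I_j'$ is the ideal of a set of $A'$-points $x_{ij}'$. All of
these lift the data over $A$.

The map $v_{j,A}$ also lifts, to a map $I_j'\to F'\subset\oh^{\oplus3}$. We have
$\Hom(I_j',\oh)=A'$, because this module contains $A'$ and has length at most
that of $A'$. So the lifted map is multiplication by a vector $v_j'$. If
$\lambda_i(v_j)=0$, then $I_j'=\oh$ near $x_i$, and therefore
$\lambda_i'(v_j')=0$. Otherwise $\lambda_i'(v_j')$ is a unit. Then the ideal of
$x_{ij}'$ is contained in that of $x_i'$, and so $x_{ij}'=x_i'$. Thus
$(\alpha',x_i',\lambda_i',v_j')$ defines a map $R\to A'$ inducing $E'$.
\epf

\section{Removing the twisted endomorphisms}\label{tight}

This is the only step that uses the vanishing of $H^0(X,K^{-1})$ directly.

\tpoint{Proposition}\label{tighten}
{\em Assume $H^0(X,K^{-1})=0$. If a coherent sheaf $E$ has an End-versal family
over $R$, then there is a nonzero vector bundle $\tilde E$ with an End-versal
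family over $R[[\mathbf t]]$, such that $\Hom(\tilde E\otimes K,\tilde E)=0$.}

\bpf
After twisting by a power of $\oh(1)$, we may assume that $E$ is globally
generated and that $E$, $E\otimes K$ and $E\otimes K^2$ have no higher
cohomology. By Serre duality,
\begin{equation}\label{positive}
\Hom(E,\oh)=\Ext^1(E,\oh)=\Ext^1(E\otimes K,\oh)=0.
\end{equation}
For any deformation $E_A$, the module $W_A=H^0(E_A)$ is free and commutes with
base change. Define $T_A$ by
$$0\to T_A\to W_A\otimes\oh\to E_A\to0.$$
Then $\Hom(\oh,T_A)=0$, and \eqref{positive} gives $\Hom(T_A,\oh)=W_A^*$. In
particular an endomorphism of $T_A$ extends uniquely to $W_A\otimes\oh$, and so
induces an endomorphism of $E_A$. Conversely, an endomorphism of $E_A$ acts on
$W_A$, and hence on $T_A$. These constructions are mutually inverse, so
\begin{equation}\label{ends}
\End(T_A)=\End(E_A).
\end{equation}

Put $\tilde E=\oh\oplus T$. Add variables to $R$ for the universal deformation
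$\alpha$ of $\oh$, and consider the family $\alpha\otimes(\oh\oplus T)$. It is
persistent by the computations above. We check that it is End-versal. By
\ref{persistent}, a persistent lift has the form $\alpha'\otimes(\oh\oplus T')$,
and the inclusion $T_A\to W_A\otimes\oh$ lifts to $T'\to W'\otimes\oh$, where
$W'$ is a free module lifting $W_A$. The cokernel $E'$ is a lift of $E_A$. The
map of free modules $W'\to H^0(E')$ is an isomorphism, as it is one over $k$.
So $T'$ is obtained from $E'$ by our construction. By \eqref{ends}, $E'$ is
persistent, and it is therefore induced from $R$.

Next, $\Hom(K,\oh)=0$ by hypothesis. Together with \eqref{positive} and the
exact sequence
$$\Hom(W\otimes K,\oh)\to\Hom(T\otimes K,\oh)\to\Ext^1(E\otimes K,\oh),$$
this gives $\Hom(\tilde E\otimes K,\oh)=0$. Since $\tilde E$ is a subsheaf of a
trivial bundle, $\Hom(\tilde E\otimes K,\tilde E)=0$.

Finally, $\tilde E$ is locally free if $E$ is, and otherwise it has smaller
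homological dimension than $E$. Performing the construction three times
therefore yields a vector bundle.
\epf

\section{From strata to deformation spaces}\label{core}

\tpoint{Theorem}\label{stratum}
{\em Let $E$ be a vector bundle of rank $r\geq1$ on $X$ with
$\Hom(E\otimes K,E)=0$. If $E$ has an End-versal family over $R$, then some
coherent sheaf $\cF$ on $X$ has a versal family over $R[[\mathbf t]]$.}

We first construct quotients of $E$ that receive the same maps from $E$ and
$E\otimes K$ as $E$ itself does, but are supported on curves. Different
quotients can then be given disjoint supports, so that they deform
independently.

\tpoint{Lemma}\label{quotient}
{\em Fix a sufficiently negative spaced bundle $P$ of rank $r+1$. Let
$u:P\to E$ be general, and let $q:E\to L$ be its cokernel.
\begin{enumerate}
\item[(a)] The support of $L$ has dimension at most $1$, and misses any curve
chosen in advance.
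\item[(b)] The map $q$ induces a bijection $\End(E)\to\Hom(E,L)$ and an
injection $\Ext^1(E,E)\to\Ext^1(E,L)$. Moreover $\Hom(E\otimes K,L)=0$.
\item[(c)] The number $e=\dim\Ext^1(E,L)$ does not depend on $u$.
\item[(d)] For any deformation $u_A:P_A\to E_A$ of $u$, the cokernel
$q_A:E_A\to L_A$ is flat. Every lift $q':E'\to L'$ of $q_A$ is the cokernel of a
lift of $u_A$.
\end{enumerate}}

\bpf
The bundle $P^\vee\otimes E$ is globally generated, and the $r\times(r+1)$
matrices of rank less than $r$ have codimension $2$. A dimension count gives
(a). Consequently the Buchsbaum--Rim complex
\begin{equation}\label{br}
0\to M\to P\xrightarrow{u}E\xrightarrow{q}L\to0,
\qquad M=\det P\otimes(\det E)^{-1},
\end{equation}
whose first map is given by the maximal minors of $u$, is exact
\cite[Theorem~A2.10]{Ei}. Put $N=\ker q=P/M$.

For $F=E$ or $F=E\otimes K$, we have $\Ext^i(F,P)=\Ext^i(F,M)=0$ for $i\leq2$.
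Hence $\Hom(F,N)=\Ext^1(F,N)=0$. Thus $\Hom(F,E)\to\Hom(F,L)$ is bijective and
$\Ext^1(F,E)\to\Ext^1(F,L)$ is injective, which proves (b). By (a) and (b),
$e=\dim\End(E)-\chi(E^\vee\otimes L)$, and \eqref{br} shows that this is
independent of $u$.

The complex \eqref{br} can be formed for $u_A$, so $L_A$ is flat by
\ref{facts}(i). Given $q'$, its kernel $N'$ is a lift of $N_A=\ker q_A$. Each
summand of $P^\vee\otimes M$ has the form
$(\det E)^{-1}(-\sum_{j\neq i}t_j)$, so $\Ext^2(P,M)=0$. Hence
$\Ext^1(P,P)\to\Ext^1(P,N)$ is onto. By \ref{facts}(ii), there is a lift $P'$
for which the surjection $P_A\to N_A$ lifts to a map $P'\to N'$. That map is
again surjective, and (d) follows.
\epf

From now on let $s=2e+1$ and $G=E^{\oplus s}$, with projections
$p_1,\dots,p_s:G\to E$. Put
$$\cM=\Hom_k\big(\Hom(G,E),\Ext^1(G,E)\big).$$
This finite-dimensional space will contain the obstruction to lifting all maps
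$G\to E$. Let $\cM_0\subset\cM$ be the subspace of maps $\xi\mapsto b\xi$, with
$b\in\Ext^1(E,E)$. These are the obstructions that can be removed by changing
the lift of $E$.

\tpoint{Lemma}\label{linear}
{\em There is a finite nonempty collection of quotients $q_i:E\to L_i$ as in
Lemma~\ref{quotient}, with pairwise disjoint supports, and there are linear
forms $z_i\in\Ext^1(G,L_i)^*$, with the following property. Suppose
$\mu\in\cM$ and $c_i\in\Ext^1(E,L_i)$ satisfy
\begin{equation}\label{key}
z_i\big(q_i\mu(\xi)+c_i\xi\big)=0
\qquad\text{for all $i$ and all $\xi\in\Hom(G,E)$.}
\end{equation}
Then $\mu\in\cM_0$. If moreover $\mu=0$, then all the $c_i$ vanish.}

\bpf
The $s$ components of a general $z\in\Ext^1(G,L)^*$ span the $e$-dimensional
space $\Ext^1(E,L)^*$. We choose all the $z_i$ with this property. The last
assertion then follows by taking $\xi=p_1,\dots,p_s$.

We choose the pairs $(q_i,z_i)$ one at a time. At each stage, the $\mu$ for
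which the equations \eqref{key} imposed so far have a solution $(c_i)$ form a
linear subspace of $\cM$. Suppose that it contains some $\mu\notin\cM_0$. As
$\cM$ is finite-dimensional, it suffices to exclude this $\mu$ by one more
pair.

Choose $q:E\to L$ with support disjoint from the earlier ones. For
$c\in\Ext^1(E,L)$, consider the linear map
$$\Phi_c:\Hom(G,E)\to\Ext^1(G,L),\qquad \xi\mapsto q\mu(\xi)+c\xi.$$
We need $z$ such that $z\circ\Phi_c\neq0$ for every $c$.

No $\Phi_c$ is zero. To see this, let $\iota:E\to G$ be the first inclusion and
put $b=\mu(p_1)\iota$. If $\Phi_c=0$, then $c=-qb$. Hence
$q(\mu(\xi)-b\xi)=0$ for all $\xi$, and Lemma~\ref{quotient}(b) gives
$\mu\in\cM_0$, a contradiction.

If $c\neq\tilde c$, then $\Phi_c-\Phi_{\tilde c}$ sends $p_1,\dots,p_s$ to
linearly independent vectors, so its rank is at least $2e+1$. Hence at most one
$\Phi_c$ has rank at most $e$, and a general $z$ does not annihilate that one.
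For each other $c$, the forms $z$ with $z\circ\Phi_c=0$ make up a subspace of
codimension greater than $e$. Since $c$ varies in a space of dimension $e$, the
union of these subspaces is not dense. So a general $z$ works.
\epf

\epoint{Proof of Theorem~\ref{stratum}}
{\em The sheaf.} Take $(q_i,z_i)$ as in Lemma~\ref{linear}, where $q_i$ is the
cokernel of $u_i:P\to E$. We now write $L=\bigoplus_iL_i$ and
$z=(z_i)\in\Ext^1(G,L)^*$. Choose an exact sequence
$$0\to B\to Q\to L\to0$$
with $Q$ spaced and sufficiently negative. By Lemma~\ref{quotient}(b) we have
$\Hom(G\otimes K,L)=0$, and by \eqref{serre} we have $\Ext^1(G\otimes K,Q)=0$.
Therefore
\begin{equation}\label{noreverse}
\Ext^1(G\otimes K,B)=0.
\end{equation}

Consider arbitrary deformations $G_A$ and $Q_A\to L_A$, and let $B_A$ be the
kernel of the latter. Since $L$ has support of dimension at most $1$, the
complex of \ref{facts}(iii) for $\RHom(G_A,L_A)$ has just two terms,
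$d_A:D_A^0\to D_A^1$. By Grothendieck--Serre duality on $\cX_A$, the complex
$\RHom(L_A,G_A\otimes K)$ is its $A$-linear dual, placed in degrees $2$ and $3$.
Using \eqref{serre} again, we get identifications
\begin{equation}\label{duality}
\Ext^1(B_A,G_A\otimes K)=\Ext^2(L_A,G_A\otimes K)
=\{z_A\in(D_A^1)^*: z_A\circ d_A=0\},
\end{equation}
compatible with restriction to quotients of $A$. In particular, $z$ defines an
extension
$$0\to G\otimes K\to\cF\to B\to0.$$

{\em The family.} Start with the End-versal family of $E$ over $R$, and deform
$G$ as the sum of $s$ copies of it. Adjoin the deformations of each $u_i$, as
in \ref{spaced}, and deform the $L_i$ as their cokernels. Then adjoin the
deformations of $Q\to L$. By Lemma~\ref{quotient}(b), every map $G\to L_i$ has
the form $q_i\xi$ with $\xi\in\Hom(G,E)$. It extends over our family, because
the family of $E$ is persistent. So $d_A=0$ over every Artin quotient $A$, and
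the module \eqref{duality} is free and commutes with base change. Add variables
to parametrize its elements that restrict to $z$. We obtain a family of
deformations of $\cF$ over a ring $R[[\mathbf t]]$.

{\em Versality.} Take $R[[\mathbf t]]\to A$ and any lift $\cF'$ of $\cF_A$. By
\eqref{noreverse} and \ref{facts}(ii), the quotient $\cF_A\to B_A$ lifts. So
there is an exact sequence
$$0\to G'\otimes K\to\cF'\to B'\to0$$
lifting the given one. By Lemma~\ref{syzygy}, $B'$ is the kernel of a lift
$Q'\to L'$. As the supports are disjoint, $L'=\bigoplus_iL_i'$.

By \eqref{duality}, the class of this extension is a form $z'$ that reduces to
$z$ and satisfies $z'\circ d_{A'}=0$. Since $d_A=0$, the entries of $d_{A'}$ lie
in the kernel of $A'\to A$, and $d_{A'}$ is the obstruction map
$o:\Hom(G,L)\to\Ext^1(G,L)$ for the lifts $G'$ and $L'$. We conclude that
\begin{equation}\label{killed}
z_i\circ o=0\quad\text{on }\Hom(G,L_i),\quad\text{for every }i.
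\end{equation}

The sheaf $G_A=E_A^{\oplus s}$ has a lift, so its obstruction class vanishes,
and hence so does that of $E_A$. Choose any lift $E'$ of $E_A$. Let
$\mu\in\cM$ be the obstruction to lifting maps $G_A\to E_A$ to maps $G'\to E'$.
(It depends only on the restriction of the map to $X$, by \ref{facts}(iii).)
Let $c_i\in\Ext^1(E,L_i)$ be the obstruction to lifting $q_{i,A}$ to a map
$E'\to L_i'$. By \ref{facts}(ii),
$$o(q_i\xi)=q_i\mu(\xi)+c_i\xi.$$
Thus \eqref{killed} is exactly \eqref{key}, and Lemma~\ref{linear} gives
$\mu\in\cM_0$. After changing $E'$ by an element of $\Ext^1(E,E)$, we may
assume that $\mu=0$. Equation \eqref{key} holds for this choice of $E'$ too, so
the lemma now gives $c_i=0$ for all $i$.

Since $\mu=0$, every map $G_A\to E_A$ lifts. Lifting the projections gives an
isomorphism $G'\cong(E')^{\oplus s}$ extending the one over $A$. Lifting the
maps $\varphi p_1$ for $\varphi\in\End(E_A)$, and restricting to the first
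summand, shows that $E'$ is persistent. Hence $E'$ is induced by a lift
$R\to A'$. Since $c_i=0$, the map $q_{i,A}$ lifts to $E'\to L_i'$, and by
Lemma~\ref{quotient}(d) this is the cokernel of a lift of $u_{i,A}$. We can
therefore lift the added variables so as to induce, in turn, the sheaves
$L_i'$, the map $Q'\to L'$, and the class $z'$. The resulting map
$R[[\mathbf t]]\to A'$ induces $\cF'$.
\epf

\section{From sheaves to curves: proof of Theorem~\ref{main} and its
consequences}\label{curves}

\tpoint{Proposition}\label{degeneracy}
{\em Let $E$ be a vector bundle of rank $r\geq2$ on $X$ whose determinant
extends to $\cX$. Suppose that $E$ has a versal family over $R$. Then there are
a smooth connected curve $C\subset X$, a line bundle $\cL$, and a versal family
for $I_C\otimes\cL$ over a ring $R[[\mathbf t]]$. This ring is also a power
series ring over the completed local ring of the Hilbert scheme of $\cX$ at
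$[C]$.}

\bpf
Let $P$ be a sufficiently negative spaced bundle of rank $r-1$, and let
$u:P\to E$ be general. The sections of $P^\vee\otimes E$ generate its $1$-jets,
so in any characteristic $u$ is transverse to the rank stratification. The loci
of corank $1$ and corank at least $2$ have codimension $2$ and at least $6$.
Hence the maximal minors of $u$ define a smooth subscheme $C$ of codimension
$2$, and there is an exact sequence \cite[Theorem~A2.10]{Ei}
\begin{equation}\label{hb}
0\to P\xrightarrow{u}E\to J\to0,\qquad
J=I_C\otimes\cL,\quad\cL=\det E\otimes(\det P)^{-1}.
\end{equation}
The bundles $E\otimes\cL^{-1}$ and $P\otimes\cL^{-1}$ have no cohomology in
degrees at most $2$. So $H^0(I_C)=H^1(I_C)=0$, and $C$ is nonempty and
connected.

Adjoin the deformations of $u$. By \ref{facts}(i), the minors of $u_A$ define a
flat deformation $C_A$ of $C$, and \eqref{hb} deforms, with
$J_A=I_{C_A}\otimes\cL_A$. Let $J'$ be a lift of $J_A$. Since $\Ext^2(E,P)=0$,
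the map $\Ext^1(P,P)\to\Ext^2(J,P)$ is onto. By \ref{facts}(ii), the class of
the extension in $\Ext^1(J_A,P_A)$ lifts to $\Ext^1(J',P')$ for a suitable lift
$P'$. So $J'$ is the cokernel of a lift of $u_A$, and our family is versal for
$J$.

Finally, let $C'$ be a lift of $C_A$. Choose a lift $\cL'$ of $\cL_A$, which is
possible by \ref{notation}. We have just seen that $I_{C'}\otimes\cL'$ is the
cokernel of a map $u'$ induced from $R[[\mathbf t]]$. The ideal of maximal
minors of $u'$ is the first Fitting ideal of $I_{C'}$. This equals $I_{C'}$,
because $I_{C'}$ is locally generated by a regular sequence of length $2$. So
$C'$ is induced from $R[[\mathbf t]]$, and the map to the Hilbert scheme is
formally smooth.
\epf

\bpoint{Proof of Theorem~\ref{main}}\label{proofmain}
We work over $\Lambda$, and assume that $H^0(X,K^{-1})=0$. Let $Z$ be of finite
type over $\Z$, and let $x$ be a $k$-point of $Z_\Lambda$. By
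Theorem~\ref{mnev}, and by taking fiber products along a chain of smooth
morphisms, some scheme is smooth both over an incidence scheme and over $Z$,
with the image of $x$ in its image. Lift $x$ to a $k$-point of this scheme. We
obtain a ring $R_0$ as in Proposition~\ref{incidence}, which becomes isomorphic
to the completed local ring of $Z_\Lambda$ at $x$ once variables are added to
both.

Apply Proposition~\ref{incidence}, Proposition~\ref{tighten} and
Theorem~\ref{stratum} in turn. The result is a coherent sheaf with a versal
family over $R_0[[\mathbf t]]$. Three applications of Lemma~\ref{syzygy}
replace it by a vector bundle. By adding summands to the last spaced bundle, we
may assume that its rank is at least $2$. This proves {\bf M3}.

The determinant of each sheaf in the construction is a product of powers of
$\oh(1)$ and $K$, since sheaves supported in codimension $2$ have trivial
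determinant. So Proposition~\ref{degeneracy} applies, and gives {\bf M1}. The
sheaf $I_C\otimes\cL$ is torsion-free of rank $1$, hence stable, and the moduli
space of stable sheaves prorepresents its deformations
\cite[Theorem~4.5.1]{HL}. This gives {\bf M2}.

We have compared completed local rings. That suffices by Artin approximation
\cite[Corollary~2.6]{Ar}: two pointed schemes of finite type over a field or an
excellent discrete valuation ring, whose completed local rings are isomorphic
over the base, have a common \'etale neighborhood.
\epf

\bpoint{Proof of Corollary~\ref{dichotomy}}
Suppose that $K\not\cong\oh$ and that $K^{-1}$ has a nonzero section. Its
divisor is nonzero, so $K$ has negative degree on a general complete
intersection curve. Then $X$ is uniruled, by the theorem of Miyaoka and Mori
\cite{MM}. Hence Theorem~\ref{main} applies to every non-uniruled $X$ with
$K\not\cong\oh$. The converse is given by the next statement, in which
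$\Lambda=k$.

\tpoint{Proposition}
{\em If $K\cong\oh$, then the type of the node $xy=0$ does not occur on the
versal deformation space of any coherent sheaf on $X$, nor on the Hilbert
scheme of smooth curves in $X$.}

\bpf
The primary obstruction for a sheaf $F$ is the Yoneda square on
$\Ext^1(F,F)$. By Serre duality, the quadratic parts of the equations of the
miniversal ring are therefore the forms $a\mapsto\tr(caa)$, for
$c\in\Ext^1(F,F)$. Their polarizations give the trilinear form
$\tau(c,a,b)=\tr(cab+cba)$. This form is symmetric, because the trace is
cyclically invariant.

If the singularity had the type of a node, these quadrics would span the line
through a product of two independent linear forms. We would have
$\tau(c,a,b)=\ell(c)\beta(a,b)$, with $\ell\neq0$ and $\beta$ of rank $2$. But
symmetry gives $\ell(c)\beta(a,b)=\ell(a)\beta(c,b)$, which forces $\beta$ to
have rank at most $1$.

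For a smooth curve $C$, any deformation $J_A$ of $I_C$ has local resolutions
$0\to\oh\to\oh^{\oplus2}\to J_A\to0$. Their minors define a canonical map
$J_A\to\det J_A$, which identifies $J_A$ with $I_{C_A}\otimes\det J_A$ for a
flat deformation $C_A$ of $C$. So the deformation space of $I_C$ is the product
of the germ of the Hilbert scheme with the smooth germ of the Picard scheme.
The second assertion thus follows from the first.
\epf

\bpoint{Proof of Corollary~\ref{secant}}
Let $X$ be the blow-up of $\proj^3$ along $\Gamma$, with exceptional divisor
$\Delta$. Then $H^1(X,\oh)=0$ and
$H^0(X,K^{-1})=H^0(\proj^3,I_\Gamma(4))=0$, so Theorem~\ref{main} applies.

The curve $C$ of Proposition~\ref{degeneracy} is transverse to $\Delta$, by the
same transversality argument applied to $u|_\Delta$. It meets each fiber of
$\Delta\to\Gamma$ at most once. Indeed, for $u$ to drop rank at two given
points is a condition of codimension $4$, while the pairs of points on a common
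fiber form a threefold. So $C$ maps isomorphically onto a curve
$\bar C\subset\proj^3$.

A deformation $C_A$ of $C$ maps isomorphically onto a deformation $\bar C_A$ of
$\bar C$, and $\bar C_A\cap\Gamma_A\cong C_A\cap\Delta_A$ is flat. Conversely,
let $\bar C_A$ be a deformation with $\bar C_A\cap\Gamma_A$ flat. This
intersection is then a Cartier divisor on the smooth $A$-curve $\bar C_A$. By
the universal property of the blow-up, $\bar C_A$ lifts uniquely to $X_A$.
Hence the Hilbert scheme of $X$ at $[C]$ and the scheme $H_{\Gamma,n}$ at
$[\bar C]$, where $n=C\cdot\Delta$, have the same completed local ring.
\epf

\bpoint{Proof of Theorem~\ref{arithmetic}}
Smooth morphisms are open, so it is enough to realize the types of closed
points of schemes $Z$ of finite type over $\Z$. Let such a point have residue
characteristic $p$, and take $k=\overline{\mathbb F}_p$ and $\Lambda=W(k)$. The
assumption of \ref{notation} holds because $H^1(X,\oh)=0$. By \ref{proofmain},
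the Hilbert scheme and $Z$, each multiplied by a suitable affine space, have
isomorphic completed local rings over $W(k)$. Artin approximation gives a
common \'etale neighborhood over the strict henselization of $\Z_{(p)}$. This
neighborhood descends to an \'etale $\Z$-algebra, and so the two points have
the same type.

For the example, blow up the origin of $\mathbb A^2_\Z\subset\proj^2_\Z$. Then
blow up, twelve more times in succession, the section over the origin on the
proper transform of the curve $y=x^4$. Call the result $S$. Over any field, an
anticanonical section of $S$ gives a polynomial $f(x,y)$ of degree at most $3$
such that $t^{13}$ divides $f(t,t^4)$. The exponents $a+4b$ with $a,b\geq0$ and
$a+b\leq3$ are distinct and at most $12$, so $f=0$. Hence every geometric fiber
of $S\times\proj^1$ has $H^0(K^{-1})=0$, and it clearly has $H^1(\oh)=0$.
\epf

}

\end{document}
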